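\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tp}{\mathsf t}
\newcommand{\row}{\mathsf r}
\newcommand{\col}{\mathsf c}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
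\newcommand{\cD}{\mathcal D}

\title{Optimal rigidity and equipartition for Littlewood--Richardson coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V_\lambda$ and $V_\mu$ be irreducible representations of $U(N)$ with highest weights of order $N$. Choose a component $V_\nu$ of $V_\lambda\otimes V_\mu$ with probability proportional to the dimension it occupies. It is known that $\nu/N$ has a limit shape, given by a free convolution. We prove that every bulk row of $\nu$ is within $N^\epsilon$ boxes of the free prediction, which is optimal. The analogous statement holds for outer products of representations of symmetric groups. For $U(N)$ we also determine the multiplicity of a typical component up to a factor $e^{o(N)}$. This is the analogue, for general tensor products, of the Vershik--Kerov entropy conjecture.
\end{abstract}

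\maketitle

\section{Introduction and main results}

Consider the decomposition
\[
V_\lambda\otimes V_\mu=\bigoplus_\nu c^\nu_{\lambda\mu}V_\nu
\]
of a tensor product of irreducible representations of $U(N)$. The labels are non-increasing $N$-tuples of integers, and the multiplicities are the Littlewood--Richardson coefficients. If $\lambda$ and $\mu$ are partitions, the same numbers decompose the outer product of the corresponding representations of symmetric groups, whose dimensions we denote by $d_\lambda,d_\mu$. Weighting each component by the dimension it occupies makes $\nu$ random. We encode it by
\[
x_i(\nu)=\nu_i-i+1,\qquad \xi(\nu)=\{x_1,x_2,\dots\}\subset\Z,\qquad \mathcal N(y)=\#\{i:x_i>y\}.
\]
We work in two settings, each with a large parameter $T$ and a fixed constant $C_0$.

\smallskip\noindent
\textbf{(U)} Here $T=N$, $|\lambda_i|,|\mu_i|\le C_0T$, $\varsigma=1$, and
\[
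\P(\nu)=\frac{c^\nu_{\lambda\mu}\dim V_\nu}{\dim V_\lambda\dim V_\mu},\qquad
\alpha_T=\sum_i\frac{\dim V_{\lambda+e_i}}{N\dim V_\lambda}\,\delta_{x_i(\lambda)/T}.
\]
\textbf{(S)} Here $\lambda,\mu$ are partitions with at most $C_0T$ rows and columns, $n=|\lambda|+|\mu|=T^2$, $\varsigma=0$, and
\[
\P(\nu)=\frac{c^\nu_{\lambda\mu}d_\nu}{\binom n{|\lambda|}d_\lambda d_\mu},\qquad
\alpha_T=\sum_i\frac{d_{\lambda+e_i}}{(|\lambda|+1)d_\lambda}\,\delta_{x_i(\lambda)/T}.
\]
Dimensions of inadmissible labels are zero. The probability measure $\alpha_T$ is the Perelomov--Popov measure in (U) and Kerov's transition measure in (S). We define $\beta_T$ from $\mu$ in the same way.

\begin{assumption}\label{ass}
The measures $\alpha_T,\beta_T$ converge weakly to $\alpha,\beta$. Neither limit is a point mass, and at least one has more than two points in its support.
\end{assumption}

Thus the two diagrams have non-trivial limit shapes, and these are not both rectangles. Let $m_T$ and $m$ be the Stieltjes transforms of the free convolutions $\alpha_T\boxplus\beta_T$ and $\alpha\boxplus\beta$. Set
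\[
\rho(E)=-\frac1\pi\arg\big(\varsigma-m(E+\ii0)\big)\in[0,1],\qquad \cB=\{E\in\R:m(E+\ii0)\in\C^+\},
\]
and define $\rho_T$ from $m_T$ likewise. We call $\cB$ the \emph{bulk}. It is open and non-empty \cite{Bel06,Bel08}. On $\cB$ the function $\rho$ is continuous with values in $(0,1)$. Outside $\cB$ it equals $0$ or $1$ almost everywhere.

\begin{thm}[Law of large numbers, \cite{Bi98,BG15,CNS}]\label{lln}
For every $E\in\R$, $T^{-1}\mathcal N(TE)\to\int_E^\infty\rho$ in probability.
\end{thm}

Lemma \ref{free} below recovers case (U), the only case we use, under Assumption \ref{ass}. Theorem \ref{lln} leaves two questions open. How far is $\nu$ from its predicted position, and how large is its multiplicity?

\subsection{Rigidity and equipartition}
We measure errors as in \cite{EKY}.

\begin{defn}\label{dom}
We write $X\prec\Phi$ if, for all $\epsilon,D>0$, we have $\P(|X|>T^\epsilon\Phi)\le T^{-D}$ once $T$ is large. If there are parameters, the threshold for $T$ is required not to depend on them.
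\end{defn}

\begin{thm}[Rigidity]\label{rig}
Suppose Assumption \ref{ass} holds, in either setting, and let $I\subset\cB$ be compact. Then
\begin{equation}\label{rigeq}
\sup_{E\in I}\Big|\mathcal N(TE)-T\int_E^\infty\rho_T\Big|\prec1 .
\end{equation}
In particular, $|\nu_i-i-TE_i|\prec1$ whenever $E_i\in I$ satisfies $T\int_{E_i}^\infty\rho_T=i$.
\end{thm}

\begin{rem}
Since $\mathcal N$ takes integer values, \eqref{rigeq} is optimal up to the factor $T^\epsilon$. No rate of convergence and no local regularity of $\lambda$ or $\mu$ is assumed.
\end{rem}

For the second question we introduce
\[
\mathsf s(t)=\frac2{\pi^2}\sum_{d=1}^\infty\frac{\sin^2(\pi td)}{d^2}\log(2\pi d),\qquad
\mathsf S=\int_\R\mathsf s(\rho(E))\,\dd E\in(0,\infty).
\]

\begin{thm}[Equipartition]\label{equi}
Suppose Assumption \ref{ass} holds in the setting (U). Then $-N^{-1}\log\P(\nu)\to\mathsf S$ in probability. Equivalently, outside a set of components that fills a vanishing fraction of $V_\lambda\otimes V_\mu$,
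\[
c^\nu_{\lambda\mu}=\frac{\dim V_\lambda\dim V_\mu}{\dim V_\nu}\,\exp\big(-N\mathsf S+o(N)\big).
\]
\end{thm}

\begin{cor}\label{count}
Fix $\theta\in(0,1)$. Under the same hypotheses, the least number of isotypic components that fill a fraction $\theta$ of $V_\lambda\otimes V_\mu$ is $\exp(N\mathsf S+o(N))$.
\end{cor}

\begin{rem}
Information on local statistics alone would bound the entropy of $\P$ only from above, because it does not see constraints between distant rows. Such constraints do occur. For two rectangles, half of the non-trivial rows of $\nu$ determine the other half \cite{St}. Our proof rules this out under Assumption \ref{ass}.
\end{rem}

\begin{rem}
Theorem \ref{rig} says nothing about the edges of the bulk. Theorem \ref{equi} concerns the whole diagram, but we obtain it without a rate and only in the setting (U).
\end{rem}

\subsection{Summary of previous results}
Biane found the link between these decompositions and free convolution, for unitary groups with very large weights \cite{Bi95} and for symmetric groups \cite{Bi98}. Bufetov and Gorin \cite{BG15} treated weights of order $N$. Collins, Novak and \'Sniady \cite{CNS} proved asymptotic freeness of the underlying matrices. Central limit theorems for polynomial statistics are due to \'Sniady \cite{Sn} and to Bufetov and Gorin \cite{BG18}.

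On short scales, Gorin \cite{Go} analyzed the Gelfand--Tsetlin patterns of a tensor product at a macroscopic distance from their top row, which is $\nu$. Gorin and Petrov \cite{GP} treated $\nu$ itself when one factor is special, and Ahn \cite{Ahn} studied its first rows. We know of no earlier bound close to \eqref{rigeq} for two general factors.

Bounds for Littlewood--Richardson coefficients on the scale $\exp(N^2)$ appear in \cite{BGH}, and the largest coefficients are estimated in \cite{PPY}. For a typical $\nu$, counting the possible labels shows that $\log\P(\nu)=O(N)$. The problem is to identify the term of order $N$. For the Plancherel measure, the existence of the corresponding limit was conjectured by Vershik and Kerov \cite{VK} and proved by A.~I.~Bufetov \cite{Bu}. Mkrtchyan \cite{Mk} proved it for tensor powers of $\C^N$. Both proofs start from product formulas for the probabilities, which a general tensor product lacks.

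Our method comes from the local single ring theorem of Bao, Erd\H os and Schnelli \cite{BES19}; see also \cite{BES17}. They obtain an optimal local law for a sum of two matrices using only a subgroup of the full unitary symmetry. The symmetry gives Ward identities, which go back in expectation to \cite{PV}. Recursive moment estimates, introduced in \cite{LS}, show that these identities hold with high probability and optimal error. Stability of the subordination equations then closes the argument. We carry this scheme over to a model with no random matrix at all. Haar measure is replaced by the trace on $V_\lambda\otimes V_\mu$, and differentiation by commutators with the Lie algebra of one factor. Section \ref{outline} describes the new difficulties.

\subsection{Notational conventions}
The letters $c,C$ denote positive constants independent of $T$. We write $e_{ij}$ for matrix units, $\|\cdot\|$ for the operator norm, $|W|$ for the Lebesgue measure of $W\subset\R$, and $\Ent$ for Shannon entropy. We put $R_0=2C_0+2$ and let $R\gg R_0$ be a constant, chosen in Section \ref{sec5}.

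\section{Preliminaries and main technical tasks}

\subsection{Free additive convolution}
Let $m_\alpha(\omega)=\int(x-\omega)^{-1}\dd\alpha(x)$ and $F_\alpha=-1/m_\alpha$. There are analytic subordination functions $\omega_A,\omega_B:\C^+\to\C^+$, equal to $z+O(1)$ near infinity, such that
\begin{equation}\label{sub}
m=m_\alpha(\omega_A)=m_\beta(\omega_B),\qquad \omega_A+\omega_B-z=-1/m .
\end{equation}
If $a,b$ are free with laws $\alpha,\beta$ under a trace $\varphi$, then for bounded $F$
\begin{equation}\label{subop}
\varphi\big(F(a)(a+b-z)^{-1}\big)=\varphi\big(F(a)(a-\omega_A)^{-1}\big);
\end{equation}
see \cite{Voi93,Bi98b}. All functions are extended to $\C^-$ by conjugation. We use the same symbols for the pair $(\alpha_T,\beta_T)$.

\begin{lem}[Lemma 5.1 and Corollary 5.2 of \cite{BES16}]\label{bounds}
Let Assumption \ref{ass} hold and let $I\subset\cB$ be compact. On $\{\operatorname{Re}z\in I,\ 0<\im z\le R\}$ both subordination functions satisfy $\im\omega\ge c$ and $|\omega|+|\omega'|\le C$. This holds for $(\alpha,\beta)$, and for $(\alpha_T,\beta_T)$ when $T$ is large.
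\end{lem}

It follows that $\im m\ge c$ and $|m|\le C$ on this domain. Write $F_\alpha(\omega)=\omega+\mathrm{const}+\int(x-\omega)^{-1}\dd\hat\alpha(x)$ with a positive measure $\hat\alpha$, and set
\[
p_A(z_1,z_2)=\int\frac{\dd\hat\alpha(x)}{(x-\omega_A(z_1))(x-\omega_A(z_2))}.
\]
Define $p_B$ likewise. Taking a divided difference of $F_\alpha$ gives
\begin{equation}\label{pA}
\int\frac{\dd\alpha(x)}{(x-\omega_A(z_1))(x-\omega_A(z_2))}=m(z_1)m(z_2)\big(1+p_A(z_1,z_2)\big).
\end{equation}

\begin{lem}\label{stab}
Let $z,z_1,z_2$ lie in the domain of Lemma \ref{bounds} or in its conjugate.
\begin{enumerate}
\item For $(\alpha_T,\beta_T)$ and large $T$, we have $|1-p_A(z,z)p_B(z,z)|\ge c$.
\item For $(\alpha,\beta)$, we have $|1+p_A(z_1,z_2)|+|1+p_B(z_1,z_2)|\ge c$.
\end{enumerate}
\end{lem}

\begin{proof}
The imaginary part of \eqref{sub} gives $p_A(z,\bar z)\le\im\omega_B/\im\omega_A$. Hence $p_A(z,\bar z)p_B(z,\bar z)\le1$, and $|p_Ap_B|\le1$ everywhere by Cauchy--Schwarz. Say $\alpha$ has more than two points in its support, so that $\hat\alpha$ has at least two. Then Cauchy--Schwarz for $p_A$ is strict unless $\omega_A(z_2)=\overline{\omega_A(z_1)}$, and in that case $p_A>0$.

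Thus $p_A=p_B=-1$ is impossible. This remains true up to the real axis, where the subordination functions extend continuously, so (2) follows by compactness. For (1), the ratio $|\int(x-\omega)^{-2}\dd\hat\alpha|/\int|x-\omega|^{-2}\dd\hat\alpha$ is at most $1-c$ on compact subsets of $\C^+$. The same holds for $\alpha_T$, since $F_{\alpha_T}\to F_\alpha$ locally uniformly.
\end{proof}

\subsection{The operator model}
In the setting (S) we take $N=n^2$. The formula $\dim V_\nu=\frac{d_\nu}{n!}\prod_{\square\in\nu}(N+\mathrm{content}(\square))$ shows that the two expressions for $\P(\nu)$ then differ by a factor $1+O(1/T)$. So from now on $\P$ is the measure defined by $U(N)$ in both settings. Put $q=N/T$, which equals $1$ in (U) and $T^3$ in (S).

Let $\E$ be the normalized trace on $\mathcal A=\mathrm{End}(V_\lambda\otimes V_\mu)$, and let $\Pi_\nu$ be the isotypic projections. Then $\E\Pi_\nu=\P(\nu)$, and we identify a function $F(\nu)$ with $\sum_\nu F(\nu)\Pi_\nu$. For $X$ in $\mathcal M=M_N(\C)\otimes\mathcal A$ put $\tr X=N^{-1}\sum_iX_{ii}\in\mathcal A$. The map $\tr$ is not cyclic, but $\E\tr$ is a trace. We denote its Schatten norms by $\|\cdot\|_p$. Appendix \ref{app} extends the relation $\prec$ to $\mathcal M$.

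Let $\mathsf E_{ij}$ and $\mathsf F_{ij}$ be the actions of $e_{ij}\in\mathfrak{gl}_N$ on the first and second factor. Following \cite{Bi95,BG15,CNS}, define the self-adjoint matrices
\[
A=\frac1T\sum_{i,j}e_{ji}\otimes\mathsf E_{ij},\qquad B=\frac1T\sum_{i,j}e_{ji}\otimes\mathsf F_{ij},\qquad H=A+B.
\]
They are \emph{invariant}, meaning that they commute with the diagonal action of $U(N)$. If $X$ is invariant, then so is $\tr X$, which therefore commutes with every $\Pi_\nu$.

By Pieri's rule $\C^N\otimes V_\nu=\bigoplus_iV_{\nu+e_i}$. The formula for the quadratic Casimir operator shows that $H$ equals $x_i(\nu)/T$ on the $i$th summand. Let $P_x$ be the spectral projection of $H$ at $x/T$. Then
\begin{equation}\label{w}
\tr P_x=\frac{w_x(\nu)}N,\qquad w_x(\nu)=\sum_i\mathbf 1(x_i=x)\frac{\dim V_{\nu+e_i}}{\dim V_\nu}.
\end{equation}
The same argument applies to $A$ and $B$. Hence $\|A\|,\|B\|,\|H\|\le R_0$. Moreover $\tr F(A)$ is a scalar, equal to $\int F\,\dd\alpha_T$ in (U) and to $\int F\,\dd\alpha_T+O(T^{-3}\|F\|_\infty)$ in (S).

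Set $G=(H-z)^{-1}$, $g=\tr G$ and $g[X]=\tr(GX)$. Comparing residues by means of Weyl's dimension formula gives
\begin{equation}\label{gamma}
\gamma(z):=1-qg(z)=\prod_{i=1}^N\frac{Tz-x_i+1}{Tz-x_i}.
\end{equation}
For $x\ne y$ the ranges of $P_x\Pi_\nu$ and $P_y\Pi_\nu$ have different types. So $\tr(P_xXP_y)=0$ for invariant $X$. For such $X$ it follows that
\begin{equation}\label{cyc}
\tr[F(H),X]=0,\qquad \|\Pi_\nu\,g[X]\|\le2\|X\|\,(\tr|G|)(\nu).
\end{equation}

The dual representation has labels $\check\nu=(-\nu_N,\dots,-\nu_1)$. Its particles are the points $1-N-x_i$. We mark objects built from $(\check\lambda,\check\mu)$ with a check.

\subsection{Key technical inputs}
Let $\eta=\operatorname{dist}(z,(-\infty,R_0])$ and $\Psi=1/(T\eta)$. Put
\[
\mathcal S_{\rm out}=\{x+\ii R:-R_0\le x\le R\}\cup\{R+\ii y:0\le y\le R\}.
\]

\begin{thm}[Local law]\label{local}
Let Assumption \ref{ass} hold, let $I\subset\cB$ be compact, and fix $\epsilon>0$. Then $g(z)-m_T(z)\prec\Psi$, uniformly on $\{E+\ii\eta:E\in I,\ T^{-1+\epsilon}\le\eta\le R\}\cup\mathcal S_{\rm out}$.
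\end{thm}

For a finite set $\Lambda\subset\Z$ let $\P_\Lambda$ be the law of $\xi\cap\Lambda$. If $x,x+1\in\Lambda$, put
\[
\Gamma_x=\sum_{\zeta\subset\Lambda:\ x\in\zeta,\ x+1\notin\zeta}\sqrt{\P_\Lambda(\zeta)\P_\Lambda(\zeta^x)},
\]
where $\zeta^x$ is $\zeta$ with its particle at $x$ moved to $x+1$.

\begin{thm}[Hopping bound]\label{hop}
Let Assumption \ref{ass} hold in the setting (U), and fix $\epsilon>0$. There is a finite union $\cC\subset\cB$ of compact intervals, with $|\cB\setminus\cC|\le\epsilon$, that has the following property. For $\Lambda=N\cC\cap\Z$ and every interval $W\subset\cC$,
\[
\liminf_{N\to\infty}\frac1N\sum_{x:\ x,x+1\in NW}\Gamma_x\ge\int_W\frac{\sin\pi\rho(E)}\pi\,\dd E.
\]
\end{thm}

\section{Proof of Theorems \ref{rig} and \ref{equi} and of Corollary \ref{count}}

\begin{proof}[Proof of Theorem \ref{rig}]
Let $\sigma$ be the indicator function of $\bigcup_i[(x_i-1)/T,x_i/T]$. Put $L=-\log(\gamma/q)$ and $L_T=-\log(\varsigma-m_T)$. By \eqref{gamma}, $\pi^{-1}\im L$ is the Poisson integral of $\sigma$. Likewise $\pi^{-1}\im L_T$ is that of $\rho_T$. Both densities lie in $[0,1]$ and vanish to the right of $R_0$. With $\eta_0=T^{-1+\epsilon}$ we therefore have
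\[
\int_E^\infty(\sigma-\rho_T)=\frac1\pi\im\int_{E+\ii\eta_0}^{R+\ii\eta_0}(L-L_T)\,\dd z+O(\eta_0\log T).
\]
Deform the contour so that it runs up to $E+\ii R$ and then along $\mathcal S_{\rm out}$. On the new contour $\varsigma-m_T$ stays away from $(-\infty,0]$, and $|q^{-1}-\varsigma|\le T^{-3}$. Theorem \ref{local} thus gives $L-L_T\prec\Psi$ there. Also $|L|\le C\log T$ deterministically. By Minkowski's inequality the integral is $\prec T^{-1}$.

Now $T\int_E^\infty\sigma=\mathcal N(TE)+O(1)$, and $\epsilon$ is arbitrary. A union bound over a grid of mesh $1/T$ proves \eqref{rigeq}. The statement on rows follows by enlarging $I$ slightly, since $\rho_T\ge c$ near $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
We follow the pattern of the relative entropy method \cite{Yau}. Take $\cC$ and $\Lambda$ from Theorem \ref{hop}.

\emph{Step 1: Sites outside $\Lambda$.} Let $\mathsf s_0(t)=-t\log t-(1-t)\log(1-t)$. The variable $\log\P_\Lambda(\xi\cap\Lambda)-\log\P(\nu)$ is non-negative. Its mean is a conditional entropy, and so is at most $\sum_{x\notin\Lambda}\mathsf s_0(\P(x\in\xi))$. Cut $[-R_0,R_0]\setminus\cC$ into short intervals, use Jensen's inequality and Theorem \ref{lln} on each, and refine the partition. This bounds the mean by
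\[
N\int_{\R\setminus\cC}\mathsf s_0(\rho)+o(N)\le\epsilon N+o(N).
\]
Also $\int_{\R\setminus\cC}\mathsf s(\rho)\le C\epsilon$. By Markov's inequality it suffices to show that
\begin{equation}\label{goal}
-\frac1N\log\P_\Lambda(\xi\cap\Lambda)\longrightarrow\int_\cC\mathsf s(\rho)\quad\text{in probability.}
\end{equation}

\emph{Step 2: Comparison with a Fermi sea.} In the Fock space $\bigwedge\ell^2(\Lambda)$ consider the unit vector
\[
\psi=\sum_{\zeta=\{y_1<\dots<y_k\}}\sqrt{\P_\Lambda(\zeta)}\;\delta_{y_1}\wedge\dots\wedge\delta_{y_k}.
\]
Let $\Gamma(x,y)=\langle\psi,c_y^*c_x\psi\rangle$, where the $c_x$ are the annihilation operators. Then $0\le\Gamma\le1$ and $\Gamma(x,x)=\P(x\in\xi)$. A hop to a neighbouring site produces no sign, so $\Gamma(x,x+1)=\Gamma(x+1,x)=\Gamma_x$.

Fix a small $\theta>0$. Cut $\cC$ into intervals $W$ on which $\rho$ is within $\theta^3$ of a constant $\rho_W\in(0,1)$. Regard the $\ell\sim N|W|$ sites of $NW$ as a cycle with shift $S$, and set
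\[
\varepsilon_W=\tfrac12(S+S^*)-\cos\pi\rho_W,\qquad K_W=\mathbf 1(\varepsilon_W>0).
\]
Let $\Gamma_W$ be the corresponding diagonal block of $\Gamma$. In the Fourier basis we find
\[
\Tr(\varepsilon_W)_+=\ell\big(\pi^{-1}\sin\pi\rho_W-\rho_W\cos\pi\rho_W\big)+O(1).
\]
Theorems \ref{hop} and \ref{lln} therefore give
\[
\Tr(\varepsilon_W)_+(1-\Gamma_W)+\Tr(\varepsilon_W)_-\Gamma_W=\Tr(\varepsilon_W)_+-\Tr\varepsilon_W\Gamma_W\le C\theta^3\ell+o(N).
\]
Every Fourier mode contributes a non-negative amount to the left side. At most $C\theta\ell$ modes have $|\varepsilon_W|\le\theta^2$. With $K=\bigoplus_WK_W$ we conclude that, for large $N$,
\begin{equation}\label{exc}
\mathsf n:=\Tr K(1-\Gamma)+\Tr(1-K)\Gamma\le C\theta N .
\end{equation}

\emph{Step 3: Relative entropy.} Let $\U$ and $\U_\theta$ be the determinantal measures on $\Lambda$ with kernels $K$ and $K_\theta=\theta+(1-2\theta)K$. Comparing correlation functions shows that $\U_\theta$ is obtained from $\U$ by flipping each site independently with probability $\theta$. Hence $|\Ent\U_\theta-\Ent\U|\le|\Lambda|\mathsf s_0(\theta)$. Also, changing one site changes $\log\U_\theta$ by at most $|\log\theta|$.

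Let $\varrho$ be the density matrix in which the Fourier modes are occupied independently, with probabilities given by the eigenvalues of $K_\theta$. Its diagonal in the basis of configurations is $\U_\theta$. By \eqref{lind} and \eqref{exc},
\[
\mathrm{KL}(\P_\Lambda\|\U_\theta)\le-\langle\psi,(\log\varrho)\psi\rangle
=\mathsf n\log\frac{1-\theta}\theta+|\Lambda|\log\frac1{1-\theta}\le C\theta|\log\theta|N .
\]
Since $\E\,(\log(\U_\theta/\P_\Lambda))_+\le1$, we get $\E|\log(\P_\Lambda/\U_\theta)|\le C\theta|\log\theta|N$.

Let $\mathcal E$ be the event $|\log\U_\theta+\Ent\U_\theta|>\theta^{1/4}N$. By \eqref{conc}, $\U_\theta(\mathcal E)\le5\exp(-c\theta^{1/2}N/\log^2\theta)$. The entropy inequality then gives
\[
\P_\Lambda(\mathcal E)\le\frac{\mathrm{KL}(\P_\Lambda\|\U_\theta)+\log2}{-\log\U_\theta(\mathcal E)}\le C\theta^{1/2}|\log\theta|^3 .
\]
So $N^{-1}(\log\P_\Lambda+\Ent\U)$ tends to zero in probability when first $N\to\infty$ and then $\theta\to0$.

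\emph{Step 4: The entropy of $\U$.} On each cycle, $\U$ is the discrete circular ensemble of \cite{Gau}. Let $r\ell$ be the rank of $K_W$, so that $r\to\rho_W$. The Vandermonde formula gives
\[
\U(\zeta)=\ell^{-r\ell}\prod_{x\ne y\in\zeta}2\Big|\sin\frac{\pi(x-y)}\ell\Big|\qquad(|\zeta|=r\ell).
\]
The two-point function at distance $d$ is $r^2-k_d^2$, where $k_d=\sin(\pi rd)/(\ell\sin(\pi d/\ell))$. We have $\sum_{d=1}^{\ell-1}k_d^2=r-r^2$ and $\prod_{d=1}^{\ell-1}2\sin(\pi d/\ell)=\ell$. The entropy per site is therefore
\[
\sum_{d=1}^{\ell-1}k_d^2\log\Big(2\ell\sin\frac{\pi d}\ell\Big)\longrightarrow\mathsf s(\rho_W),
\]
by dominated convergence. As $\mathsf s$ is continuous, letting $\theta\to0$ proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
There is a set of probability $1-o(1)$ on which $\P(\nu)=\exp(-N\mathsf S+o(N))$. It has $\exp(N\mathsf S+o(N))$ elements. Any set of probability $\theta$ meets it in a set of probability $\theta-o(1)$.
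\end{proof}

\section{Ward identities and recursive moment estimate}

\subsection{Outline of the strategy of proof}\label{outline}
In \cite{BES19}, a Ward quantity is integrated by parts against its own powers. Here the Ward quantity turns out to be $\tr[B,X]$, the failure of $\tr$ to be cyclic. Cyclicity of $\E\tr$ plays the role of integration by parts.

Two difficulties are new. First, matrix entries do not commute, so differentiating a trace produces products of partial transposes, and partial transposition is not bounded in operator norm. We control these products by exact identities in the spirit of the Yangian relations \cite{Mo}. Second, the approximate subordination functions are non-normal operators, so the continuity argument cannot be run sample by sample. In Section \ref{sec5} we run it on the rank of their large part.

Section \ref{sec6} proves Theorem \ref{hop}. It uses the identities and the moment inequality of this section on the macroscopic scale only.

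\subsection{Ward identities}
For $X,Y\in\mathcal M$ define
\[
(X^\tp)_{ij}=X_{ji},\qquad X\star Y=(X^\tp Y^\tp)^\tp,\qquad \row(X)=\tr XX^*,\qquad\col(X)=\tr X^*X .
\]
Thus $(X\star Y)_{ij}=\sum_kX_{kj}Y_{ik}$. Both $\row$ and $\col$ are unchanged by $X\mapsto X^\tp$, so
\begin{equation}\label{rc}
\row(X\star Y)\le\|Y^\tp\|^2\row(X),\qquad\col(X\star Y)\le\|X^\tp\|^2\col(Y).
\end{equation}
The full transpose of $H^\tp$ is $-\check H$. Hence the eigenvalues of $H^\tp-q$ have the form $(x_i-1)/T$, and they lie in $(-\infty,R_0]$. The same holds for $A$ and $B$, and $\|A^\tp\|,\|B^\tp\|\le Cq$.

Put $\partial_{ij}X=[\mathsf F_{ij},X]$ and $\dv X=N^{-1}\sum_{i,j}e_{ji}\partial_{ij}X$. Directly from the definitions,
\begin{equation}\label{div}
BX-X\star B=q\dv X,\qquad \tr[B,X]=q\tr\dv X .
\end{equation}
Invariance gives $\partial_{ij}A=0$ and $\partial_{ij}B=[B,e_{ij}]$. Hence $\partial_{ij}G=G[e_{ij},B]G$. Whenever $\partial_{ij}X$ is a finite sum $\sum X'e_{ij}X''$, with $X',X''$ independent of $i,j$, we have
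\begin{equation}\label{legs}
\dv X=\sum(\tr X')X'',\qquad [B,\tr X]=\frac1{NT}\sum X'\star X'' .
\end{equation}

\begin{lem}\label{ward}
Let $Q$ be a function of $A$, and put $\cD_Q=\tr[B,GQ]$. Then
\begin{align}
G^\tp&=\gamma\,(H^\tp-q-z)^{-1},\label{w1}\\
GQ\,\gamma&=Q\star G-qG\,g[Q],\label{w2}\\
\gamma\,BGQ&=(GQ)\star B-q\,g[B]\,GQ,\label{w3}\\
q^{-1}\gamma\,\cD_Q&=g\tr Q-g\,g[Q(A-z)]-g[B]\,g[Q].\label{w4}
\end{align}
\end{lem}

\begin{proof}
We have $[\mathsf E_{ij}+\mathsf F_{ij},G]=[G,e_{ij}]$. The computation behind \eqref{div} then gives $HG-G\star H=q(g-G)$. Transposing yields \eqref{w1}.

The entries of $Q$ commute with those of $B$. Since $[\mathsf E_{ij},Q]=[Q,e_{ij}]$, they satisfy $T[Q_{sj},A_{kl}]=\delta_{sl}Q_{kj}-Q_{sl}\delta_{kj}$. Therefore
\[
(Q\star G-GQ)_{ij}=-\sum_{s,k,l}G_{ik}[Q_{sj},A_{kl}]G_{ls}=-q(GQ)_{ij}\,g+qG_{ij}\tr(QG).
\]
Together with \eqref{cyc}, this is \eqref{w2}.

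By \eqref{legs}, $\dv(GQ)=(gB-g[B])GQ$. Inserting this into \eqref{div} gives \eqref{w3}, and also
\[
\cD_Q=q\big(g\tr(BGQ)-g[B]g[Q]\big).
\]
Finally $BG=1-(A-z)G$, and $\tr[A,GQ]=-\cD_Q$ by \eqref{cyc}. Hence $\tr(BGQ)=\tr Q-g[Q(A-z)]+\cD_Q$, which gives \eqref{w4}.
\end{proof}

\subsection{Recursive moment estimate}
Put $|X|_p=(\|\row(X)\|_p+\|\col(X)\|_p)^{1/2}$. The proof of the next lemma uses a mean value trace inequality, as in the matrix version of Stein's method \cite{MJ}.

\begin{lem}\label{stein}
Let $X\in\mathcal M$ and $\cD=\tr[B,X]$. For every integer $p\ge1$,
\[
\|\cD\|_{2p}^2\le Cp\,|X|_p\,|[B,\cD]|_p .
\]
\end{lem}

\begin{proof}
Since $\cD^*=-\tr[B,X^*]$, we may pass to real and imaginary parts and assume $\cD=\cD^*$. Let $Y=[\cD,B]$, and let $\cD=\sum_ss\,\pi_s$ be the spectral decomposition. Cyclicity of $\E\tr$ gives
\[
\E\cD^{2p}=\E\tr\big(X[\cD^{2p-1},B]\big)=\sum_{s\ne t}\frac{s^{2p-1}-t^{2p-1}}{s-t}\,\E\tr(\pi_tX\pi_sY).
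\]
The quotient is at most $2p(s^{2p-2}+t^{2p-2})$ in modulus. By Cauchy--Schwarz,
\[
\E\cD^{2p}\le2p\big(\|X\cD^{p-1}\|_2\|\cD^{p-1}Y\|_2+\|\cD^{p-1}X\|_2\|Y\cD^{p-1}\|_2\big).
\]
H\"older's inequality gives $\|X\cD^{p-1}\|_2^2=\E[\cD^{2p-2}\col(X)]\le\|\cD\|_{2p}^{2p-2}\|\col(X)\|_p$. The other three factors are bounded in the same way. Now divide by $\|\cD\|_{2p}^{2p-2}$.
\end{proof}

Let $M=M_A=(A-\omega_A)^{-1}$, where $\omega_A$ belongs to $(\alpha_T,\beta_T)$. Our control parameter is the following function of $\nu$:
\[
\Theta(z)=1+\tr|G|+|g|^{-1}+q|\gamma|^{-1}.
\]
On the domain of Theorem \ref{local} we have $\Theta\le T^C$. Given a small $\kappa>0$, we write $X\lessdot\Phi$ if $X\prec T^{C\kappa}\Phi$ with a numerical constant $C$.

\begin{lem}\label{Dbound}
Let $z$ be as in Theorem \ref{local}, and suppose $\Theta(z)\prec T^\kappa$. Then $\cD_M,\cD_{M^2}\lessdot\Psi$.
\end{lem}

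\begin{proof}
Let $Q$ be a combination of $1,A,M,M^2$ with bounded coefficients. The point $\omega_A$ is at distance at least $c$ from $(-\infty,R_0]$, so $\|Q\|\le C$. We also have $\|Q^\tp\|\le Cq$. For $M$ this is \eqref{w1} with $\mu=0$, and for $M^2$ it follows by Cauchy's formula. By \eqref{cyc}, the operators $g[Q]$, $g[B]$ and $(\gamma/q)^{\pm1}$ are all $\lessdot1$.

Call $X$ \emph{regular} if $X^\tp\lessdot q/\eta$ and $\row(X),\col(X)\lessdot1/\eta$. This property survives multiplication on either side by $y\in\mathcal A$ with $y\lessdot1$. We check it for four matrices.
\begin{itemize}
\item $G$ is regular, by \eqref{w1} and $\row(G)=\col(G)\le\eta^{-1}\tr|G|$.
\item $GQ$ is regular. Indeed $\row(GQ)\le C\row(G)$, and the other two bounds follow from \eqref{w2} and \eqref{rc}.
\item $BGQ$ is regular. Indeed $\col(BGQ)\le C\col(GQ)$, and the other two bounds follow from \eqref{w3} and \eqref{rc}.
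\item $GB=1-G(A-z)$ is regular.
\end{itemize}
By \eqref{legs},
\[
[B,g[Q]]=\frac1{NT}\big(G\star(BGQ)-(GB)\star(GQ)\big).
\]
By \eqref{rc} and \eqref{rules}, both $\row$ and $\col$ of this matrix are $\lessdot(NT)^{-2}q^2\eta^{-3}=T^{-4}\eta^{-3}$.

Now let $Q=M$ or $M^2$. Since $g[B]=1-g[A-z]$, equation \eqref{w4} expresses $\cD_Q$ as a polynomial in $q/\gamma$ and traces $g[Q']$ of the type just treated. Moreover $[B,q/\gamma]=(q/\gamma)[B,g](q/\gamma)$. By the Leibniz rule, $\row$ and $\col$ of $[B,\cD_Q]$ are $\lessdot T^{-4}\eta^{-3}$ as well. Lemma \ref{stein} with $X=GQ$ gives $\cD_Q\lessdot(\eta^{-1/2}\,T^{-2}\eta^{-3/2})^{1/2}=\Psi$.
\end{proof}

Everything in this section also holds with $A$ and $B$ interchanged.

\section{Local law: proof of Theorem \ref{local}}\label{sec5}

In this section $m$ stands for $m_T$.

\subsection{Approximate subordination}
Define
\[
\delta_A=z-\omega_A-g^{-1}g[B],\qquad\delta_B=z-\omega_B-g^{-1}g[A],\qquad u=\frac1m-\frac1g .
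\]
By \eqref{sub}, $\delta_A+\delta_B=u$. Note that $u$ is a function of $\nu$, whereas $\delta:=\delta_A$ is only an invariant operator.

Suppose $\Theta(z)\prec T^\kappa$. Equation \eqref{w4} with $QM$ in place of $Q$ reads
\[
g[Q]=\tr(QM)+\delta_A\,g[QM]-\frac\gamma{qg}\cD_{QM}.
\]
Use this for $Q=1$ and $Q=M$, together with Lemma \ref{Dbound} and \eqref{pA}. We obtain
\[
g-m=m^2(1+p_A)\delta_A+\delta_A^2\,g[M_A^2]+\text{error},\qquad\text{error}\lessdot\Psi,
\]
where $p_A=p_A(z,z)$. Since $g-m=m^2u+m^2gu^2$, this becomes
\begin{equation}\label{sys0}
\delta_B-p_A\delta_A=\delta_A^2\,m^{-2}g[M_A^2]-gu^2+\text{error}.
\end{equation}
The same equation holds with $A$ and $B$ interchanged. By Lemma \ref{stab}(1) we may invert the linear part of this system. Substituting $\delta_B=u-\delta$, we get
\begin{equation}\label{sys}
\delta=\delta^2b_1+u\delta b_2+u^2b_3+\epsilon_1,\qquad u=\delta^2b_4+u\delta b_5+u^2b_6+\epsilon_2 .
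\end{equation}
All operators here are invariant, $\epsilon_j\lessdot\Psi$, and $\|\Pi_\nu b_j\|\le C\Theta(\nu)$.

\subsection{Large $|z|$}
On $\mathcal S_{\rm out}$, expansion in $1/z$ gives $|g|,|m|\asymp1/R$ and $p_A,p_B=O(R^{-2})$. So \eqref{sys} holds there too, with $\|\delta\|+\|u\|\le C$ and $\|b_j\|\le C/R$. These constants do not depend on $R$. Fix $R$ so large that the quadratic terms can be absorbed into the left sides in every norm $\|\cdot\|_p$. Since $\Theta$ is bounded on $\mathcal S_{\rm out}$, we may take $\kappa$ arbitrarily small. Hence
\begin{equation}\label{init}
\delta,u\prec T^{-1}\qquad\text{on }\mathcal S_{\rm out}.
\end{equation}
As $g-m=mgu$, this proves Theorem \ref{local} on $\mathcal S_{\rm out}$.

\subsection{Continuity argument}
\begin{lem}\label{cont}
There is a numerical constant $C_1$ with the following property. Let $E\in I$ and $\eta_*\ge T^{-1+C_1\kappa}$. If $\Theta(E+\ii\eta)\prec T^\kappa$ for $\eta_*\le\eta\le R$, then $\delta,u\lessdot\Psi$ on the same segment.
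\end{lem}

\begin{proof}
Put $t=T^{-3\kappa}$ and $z_k=E+\ii(R-kT^{-10})$, as long as $\im z_k\ge\eta_*$. Since $|g|\ge c\eta$ and $\|G\|\le1/\eta$, both $\delta$ and $u$ change by at most $T^{-4}$ in norm from $z_k$ to $z_{k+1}$. Choose $C_1$ so large that $\epsilon_j\prec T^{-7\kappa}$.

Fix $\nu$ and restrict all operators to the range of $\Pi_\nu$. We measure ranks as fractions of its dimension. Let $r_k(\nu)$ be the sum of the fractions of singular values of $\epsilon_1(z_k)$ and $\epsilon_2(z_k)$ that exceed $t^2$. For $k=0$, add the fraction of singular values of $\delta(z_0)$ that exceed $t$. By \eqref{init}, $\E\sum_kr_k\le T^{-D}$ for every $D$.

Call $\nu$ \emph{good} if $\sum_kr_k\le1/10$, $|u(z_0)|\le t$, and $\|b_j(z_k)\|\le T^{2\kappa}$ for all $j,k$. The probability that $\nu$ is not good is at most $T^{-D}$ for every $D$. For good $\nu$ we claim that, for all $k$,
\begin{equation}\label{claim}
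|u(z_k)|\le t,\qquad \delta(z_k)=\delta'+\delta''\quad\text{with}\quad\|\delta'\|\le t,\quad\operatorname{rank}\delta''\le\sum_{j\le k}r_j .
\end{equation}
This is true for $k=0$. If it holds at $z_k$, then it holds at $z_{k+1}$ with $2t$ in place of $t$ and the same $\delta''$.

Consider the second equation of \eqref{sys} at $z_{k+1}$. It writes the scalar $u$ as an operator of norm at most $Ct^2T^{2\kappa}\le t$ plus an operator of rank less than $1$. Testing on a vector in the kernel of the latter gives $|u|\le t$. Next, rewrite the first equation as
\[
\delta\,(1-\delta'b_1-ub_2)=u^2b_3+\epsilon_1+\delta\,\delta''b_1 .
\]
The bracket has an inverse of norm at most $2$. The right side is an operator of norm at most $t/2$ plus one of rank at most $r_{k+1}+\operatorname{rank}\delta''$. This proves \eqref{claim} at $z_{k+1}$.

It follows that $\delta,u\prec t$ on the whole segment. By \eqref{sys}, a bound $\delta,u\prec\Phi$ now improves to $\delta,u\prec T^{-2\kappa}\Phi+T^{C\kappa}\Psi$. Finitely many iterations finish the proof.
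\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $\kappa\le\epsilon/(C_1+1)$. The hypothesis of Lemma \ref{cont} holds deterministically for $\eta_*=1$. Suppose it holds for some admissible $\eta_*$. Then $g-m=mgu\lessdot\Psi$ on the segment. After enlarging $C_1$, we get $c\le\im g\le C$ at each of its points, with probability $1-T^{-D}$.

The function $\eta\im g(E+\ii\eta)$ increases in $\eta$, and $\eta^{-1}\im g(E+\ii\eta)$ decreases. So $cT^{-\kappa}\le\im g\le CT^\kappa$ for $\eta\ge\eta_*T^{-\kappa}$, with the same probability. Moreover $|g|\ge\im g$, $|\gamma|/q\ge\im g$, and
\[
\tr|G(E+\ii\eta)|\le C+C\sum_{j\ge0:\,2^j\eta\le R}\im g(E+\ii2^j\eta).
\]
Thus the hypothesis holds for $\eta_*T^{-\kappa}$. After at most $1/\kappa$ steps we have $g-m\lessdot\Psi$ for all $\eta\ge T^{-1+\epsilon}$. All bounds are uniform in $E\in I$, and $\kappa$ is arbitrarily small.
\end{proof}

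\section{Hopping bound: proof of Theorem \ref{hop}}\label{sec6}

We are now in the setting (U), so $T=N$ and $q=1$. The idea is to move a particle by one step and to compensate by moving a second particle inside a small reservoir disjoint from $\Lambda$. The matrix $A$ defines a symmetric flux for such moves. We show that the total flux out of a configuration is asymptotically explicit.

\subsection{The macroscopic limit}
Let $a,b$ be free with laws $\alpha,\beta$ under $\varphi$, and put $h=a+b$. The convergence of expectations in the next lemma is the theorem of \cite{CNS}.

\begin{lem}\label{free}
For every non-commutative polynomial $X$, we have $\|\tr X(A,B)-\varphi(X(a,b))\|_2\to0$.
\end{lem}

\begin{proof}
For a word $X$ we have $BX=X\star B+\dv X$, and similarly for $AX$. By \eqref{legs}, $\dv X$ involves only words no longer than $X$. Induction on the length gives $\|X^\tp\|\le C_X$. So by \eqref{rc} and \eqref{legs}, $|[B,\tr X]|_1=O(N^{-2})$. Since $\tr[B,X]=\sum\tr X'\tr X''$, Lemma \ref{stein} yields $\|\tr[B,X]\|_2=O(1/N)$. The same holds for $A$, so $\tr$ is cyclic up to $O(1/N)$.

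It remains to show that $\tr X\to0$ when $X$ is an alternating product of centered polynomials in $A$ and in $B$. We use induction on the number of factors. If the first and last factors are of the same type, cyclicity reduces that number. Otherwise, by symmetry, $X=B_1A_1\cdots B_kA_k$. Then $\partial_{ij}B_l=[B_l,e_{ij}]$ shows that $\tr\dv X$ equals $-\tr X$ plus products of traces of shorter alternating words.
\end{proof}

In particular $g\to m$ in probability, which by \eqref{gamma} gives Theorem \ref{lln} in the setting (U).

Define a derivation by $\partial F(a)=0$ and $\partial b=b\otimes1-1\otimes b$, and write $\partial X=\sum X'\otimes X''$. Passing to the limit in $\E\tr\dv X=0$ gives
\begin{equation}\label{limward}
\sum\varphi(X')\varphi(X'')=0,
\end{equation}
an identity of Voiculescu \cite{Voi99}. By uniform approximation $X$ may contain continuous functions of $a$. By Neumann series and analytic continuation it may also contain resolvents $G=(h-z)^{-1}$, with $\partial G=G\otimes bG-Gb\otimes G$.

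\subsection{Ergodicity}
On $\cB$ let $f=\pi^{-1}\im m$ be the density of $h$. For $Q\in C^*(a,b)$ define a measure on $\R^2$ by
\[
\Sigma_Q(W\times W')=\varphi\big(\mathbf 1_W(h)\,Q\,\mathbf 1_{W'}(h)\,Q^*\big).
\]
Part (2) below plays the role that ergodicity has in Shnirelman's theorem \cite{Shn}.

\begin{lem}\label{erg}
\begin{enumerate}
\item For $Q\in C^*(a,b)$ and $E\in\cB$, the limit
\[
\langle Q\rangle_E=\lim_{\eta\downarrow0}\frac{\varphi(Q\im G(E+\ii\eta))}{\im m(E+\ii\eta)}
\]
exists locally uniformly. It is a state in $Q$ and is continuous in $E$.
\item The restriction of $\Sigma_Q$ to the diagonal of $\cB^2$ is $|\langle Q\rangle_E|^2f(E)\,\dd E$.
\item Off the diagonal, $\Sigma_a$ is absolutely continuous on $\cB^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let all spectral parameters have real part in a compact subset of $\cB$, and put $M=(a-\omega_A)^{-1}$. By \eqref{subop}, $\varphi(Gb)=(z-\omega_A)m$. Also $(b-z+\omega_A)G=1-(a-\omega_A)G$. A \emph{word of degree $k$} is a product $X=F_0(a)bF_1(a)\cdots bF_k(a)$ with continuous $F_j$. Every left leg $X'$ of $\partial X$ has degree less than $k$, except for one of the form $Yb$, where $Y$ has degree $k-1$.

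(1) Applying \eqref{limward} to $GXM$ gives
\[
\varphi(GX)=\varphi(XM)+m^{-1}\sum\varphi(GX')\varphi(X''M).
\]
Moreover $\varphi(GYb)=\varphi(Y)-\varphi(GY(a-z))$. By induction on $k$ and Lemma \ref{bounds},
\begin{equation}\label{one}
|\varphi(GX)|\le C_k\prod_j\|F_j\|_\infty,
\end{equation}
and $\varphi(GX)$ extends continuously to $\cB$ from either half-plane. This proves (1) for polynomials. The general case follows because states are contractions.

(2) Let $Q$ be a polynomial, and put $Z=G_1QG_2$, where the index $j$ means evaluation at $z_j$. Apply \eqref{limward} to $ZXM_1$. The terms in which $\partial$ hits $Q$ are bounded, by \eqref{one}. We obtain
\begin{equation}\label{two}
m_1\varphi(ZX)=\varphi(Z)\varphi(bG_2XM_1)-\varphi(Zb)\varphi(G_2XM_1)+\sum\varphi(ZX')\varphi(X''M_1)+O(1).
\end{equation}
Also $\varphi(ZYb)=-\varphi(ZY(a-z_1))+O(1)$. Induction on the degree gives
\[
\varphi(ZX)=l_1(X)\varphi(Z)+l_2(X)\varphi(Zb)+O(1),
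\]
with bounded coefficients that do not depend on $Q$. For $X=1$, \eqref{two}, \eqref{subop} and \eqref{pA} give
\begin{equation}\label{three}
\big(1+p_A(z_1,z_2)\big)\varphi(Zb)=l_3\,\varphi(Z)+O(1),
\end{equation}
with $l_3$ of the same kind.

Take $z_2=z=E+\ii\eta$ and $z_1=\bar z$. Then $p_A>0$, so $\varphi(ZX)=l(X)\varphi(Z)+O(1)$. Here $\varphi(Z)=\varphi(Q\im G)/\eta$. The choice $Q=1$ shows that $l(X)=\varphi(X\im G)/\im m+O(\eta)$. Taking $X=Q^*$, we find
\[
\int\frac{\eta\,\dd\Sigma_Q(x,y)}{(x-\bar z)(y-z)}=\eta\,\varphi(G^*QGQ^*)\longrightarrow\pi f(E)|\langle Q\rangle_E|^2
\]
locally uniformly in $E$. Since $\eta\varphi(G^*G)\le C$, this extends to all $Q\in C^*(a,b)$. Integrate against $\chi(E)\,\dd E$ with $\chi\in C_c(\cB)$. The integrated kernel is bounded by $\pi\|\chi\|_\infty$ and tends to $\pi\chi(x)\mathbf 1(x=y)$. Dominated convergence proves (2).

(3) Let $|z_1-z_2|\ge c$. By the resolvent identity and \eqref{one}, $\varphi(Z)=O(1)$. By Lemma \ref{stab}(2), either \eqref{three} with $Q=a$ bounds $\varphi(G_1aG_2b)$, or its counterpart with $a$ and $b$ interchanged bounds $\varphi(G_1bG_2a)$. In both cases $a=h-b$ gives $\varphi(G_1aG_2a)=O(1)$. This holds for all choices of half-planes. Hence, for separated intervals $W,W'$ of length $\eta$ centered at $E_1,E_2$,
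\[
\Sigma_a(W\times W')\le4\eta^2\varphi\big(\im G(E_1+\ii\eta)\,a\,\im G(E_2+\ii\eta)\,a\big)\le C\eta^2.\qedhere
\]
\end{proof}

\begin{lem}[Choice of the reservoir]\label{res}
Let $\epsilon>0$. There are a bounded continuous function $\vartheta\ge0$ and a finite union $\cC\subset\cB$ of compact intervals with the following properties: $|\cB\setminus\cC|\le\epsilon$, $\vartheta$ vanishes near $\cC$, and $v(E):=\langle a\vartheta(h)a\rangle_E>0$ on $\cC$.
\end{lem}

\begin{proof}
Define $\Sigma^E$ by $\int F\,\dd\Sigma^E=\langle aF(h)a\rangle_E$. By Stieltjes inversion, $\Sigma_a=f(E)\,\dd E\,\Sigma^E(\dd y)$ on $\cB\times\R$. By Lemma \ref{erg}, for almost every $E$ the measure $\Sigma^E$ has no atom in $\cB\setminus\{E\}$, and
\[
\Sigma^E(\R\setminus\{E\})=\langle a^2\rangle_E-\langle a\rangle_E^2 .
\]
By \eqref{subop}, this is the variance of the probability measure proportional to $|x-\omega_A(E)|^{-2}\dd\alpha(x)$. It is therefore positive.

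Let $\epsilon'>0$. Take a finite union $I\subset\cB$ of compact intervals with $|\cB\setminus I|\le\epsilon'$. Cut $I$ into intervals of length at most $1/k$, and select each independently with probability $\epsilon'$. Let $\mathcal R$ be the union of $\R\setminus I$ and the interiors of the selected intervals. For almost every $E\in I$, either $\Sigma^E$ charges $\R\setminus I$, or the number of intervals whose interior it charges tends to infinity with $k$. So the probability that $\Sigma^E(\mathcal R)=0$ tends to zero. For large $k$ there is thus a realization with
\[
|\mathcal R\cap I|+|\{E\in I:\Sigma^E(\mathcal R)=0\}|\le C\epsilon'.
\]
Put $\vartheta=\min(1,\operatorname{dist}(\cdot,\R\setminus\mathcal R))$. Choose $\cC$ to nearly exhaust the open set $\{v>0\}\cap\operatorname{int}(I\setminus\mathcal R)$, and take $\epsilon'$ small.
\end{proof}

\subsection{Detailed balance}
\begin{proof}[Proof of Theorem \ref{hop}]
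Take $\vartheta$, $\cC$ and $v$ from Lemma \ref{res}. Define the flux
\[
J(\nu,\nu')=N\,\E\tr(\Pi_\nu A\Pi_{\nu'}A)=N^{-2}\sum_{i,j}\E(\Pi_\nu\mathsf E_{ji}\Pi_{\nu'}\mathsf E_{ij})\ge0 .
\]
It is symmetric in $\nu,\nu'$. In the dual representation $\mathsf E_{ij}$ is replaced by minus its transpose and $\Pi_\nu$ by its transpose. So $\check J(\check\nu,\check\nu')=J(\nu,\nu')$.

Suppose $\Pi_{\nu'}P_yAP_x\Pi_\nu\ne0$. Since $A$ is invariant, $\nu+e_i=\nu'+e_j$ with $x=x_i(\nu)$ and $y=x_j(\nu')$. If $\nu'=\nu$, then $x=y$. Otherwise $\xi(\nu')$ arises from $\xi(\nu)$ by the moves $x\to x+1$ and $y+1\to y$, and the pair $(\nu,\nu')$ determines $(x,y)$. For $x\in\Lambda$, put $j_x(\nu,\nu')=\vartheta(y/N)J(\nu,\nu')$ for such pairs, and $j_x=0$ for all others. Set
\[
J_x^+(\nu)=\sum_{\nu'}j_x(\nu,\nu'),\qquad J_x^-(\nu')=\sum_\nu j_x(\nu,\nu'),\qquad\bar J_x=\sum_{\nu,\nu'}j_x(\nu,\nu').
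\]

\emph{Step 1: The outgoing flux.} Since $\vartheta(x/N)=0$, we have $J_x^+(\nu)=N\,\E\tr(\Pi_\nu P_xA\vartheta(H)AP_x)$. Extend $v$ continuously from $\cC$ to $\R$, and let $Q=A\vartheta(H)A-v(H)$. Put
\[
e_x^+=\sum_\nu\big|J_x^+(\nu)-v(x/N)\P(\nu)w_x(\nu)\big|.
\]
By \eqref{w},
\[
\frac1N\sum_{x\in\Lambda}e_x^+\le\Big\|\sum_{x\in\Lambda}P_xQP_x\Big\|_1\le\Big(\sum_{x\in\Lambda}\|P_xQP_x\|_2^2\Big)^{1/2}.
\]
The last sum is the mass that the finite $N$ analogue of $\Sigma_Q$ gives to the closed set $\{(E,E):E\in\cC\}$. By Lemma \ref{free} these measures converge weakly. By Lemma \ref{erg}(2) the limit gives this set no mass. Hence $\sum_{x\in\Lambda}e_x^+=o(N)$.

\emph{Step 2: The incoming flux.} By \eqref{gamma}, $\check\gamma(z)=1/\gamma(-1-z)$, and the same relation holds for each factor separately. This transformation preserves the degree of a rational function. So the dual pair satisfies Assumption \ref{ass}, and $1-\check m(z)=1/(1-m(-1-z))$. Thus the dual bulk is $-1-\cB$. Write $1-m(E+\ii0)=re^{-\ii\pi\rho}$, and let $\check f(E)$ be the dual density at $-1-E$. Then
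\begin{equation}\label{ff}
f=\frac{r\sin\pi\rho}\pi,\qquad\check f=\frac{\sin\pi\rho}{\pi r}.
\end{equation}
In dual coordinates, the move from $\nu'$ back to $\nu$ has parameters $(-N-x,-N-y)$. Apply Step 1 to the dual pair, with the function $\vartheta(-1-\cdot)$. It yields a continuous function $\check v$ on $\cC$ such that
\[
e_x^-=\sum_{\nu'}\big|J_x^-(\nu')-\check v(x/N)\P(\nu')w_x^-(\nu')\big|\qquad\text{satisfies}\qquad\sum_{x\in\Lambda}e_x^-=o(N).
\]
Here $w_x^-(\nu')=\dim V_{\nu'-e_i}/\dim V_{\nu'}$ if $x_i(\nu')=x+1$, and $w_x^-(\nu')=0$ if $x+1\notin\xi(\nu')$.

We can now compute $\bar J_x$ in two ways. For continuous $\chi$ and any interval $W\subset\cC$, Lemma \ref{free} gives
\begin{equation}\label{bal}
\frac1N\sum_{x\in NW}\chi(x/N)\bar J_x\longrightarrow\int_W\chi vf=\int_W\chi\check v\check f .
\end{equation}
Therefore $vf=\check v\check f$ on $\cC$. In particular $\check v>0$ there.

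\emph{Step 3: Conclusion.} Let $x,x+1\in\Lambda$ and $j_x(\nu,\nu')>0$. Then $y$ is at distance at least $cN$ from $\Lambda$. So if $\xi(\nu)\cap\Lambda=\zeta$, then $\xi(\nu')\cap\Lambda=\zeta^x$. Summing over the pairs with a given $\zeta$, we have
\[
\sum j_x(\nu,\nu')\frac{\P(\nu)}{J_x^+(\nu)}\le\P_\Lambda(\zeta),\qquad\sum j_x(\nu,\nu')\frac{\P(\nu')}{J_x^-(\nu')}\le\P_\Lambda(\zeta^x).
\]
Write $J_x^+=s^+v\,\P\,w_x$ and $J_x^-=s^-\check v\,\P\,w_x^-$, with $v,\check v$ evaluated at $x/N$. Cauchy--Schwarz gives
\[
\Gamma_x\ge\sum_{\nu,\nu'}\frac{j_x(\nu,\nu')}{\big(v\check v\;w_x(\nu)w_x^-(\nu')\;s^+(\nu)s^-(\nu')\big)^{1/2}}.
\]
If $\nu'=\nu+e_i-e_j$ and $d=x_i(\nu)-x_j(\nu)$, then Weyl's formula gives
\[
w_x(\nu)w_x^-(\nu')=\frac{\dim V_{\nu+e_i}\dim V_{\nu-e_j}}{\dim V_\nu\dim V_{\nu'}}=\frac{(d+1)^2}{d(d+2)}=1+O(N^{-2}).
\]
Next, $(s^+s^-)^{-1/2}\ge1-(1-1/s^+)_+-(1-1/s^-)_+$, and $\sum_{\nu,\nu'}j_x\,(1-1/s^\pm)_+\le e_x^\pm$. Hence
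\[
\Gamma_x\ge\frac{1-CN^{-2}}{\sqrt{v\check v}}\,\big(\bar J_x-e_x^+-e_x^-\big).
\]
Sum over $x$ and use \eqref{bal} with $\chi=(v\check v)^{-1/2}$. The right side, divided by $N$, tends to $\int_W(f\check f)^{1/2}$. By \eqref{ff} this equals $\int_W\pi^{-1}\sin\pi\rho$.
\end{proof}

\appendix
\section{}\label{app}

\subsection{Stochastic domination for operators}
All operators to which we apply $\prec$ have norm at most $T^C$, and all bounds satisfy $\Phi\ge T^{-C}$. For $X\in\mathcal M$ we write $X\prec\Phi$ if $\|X\|_p\le T^\epsilon\Phi$ for all $p$ and $\epsilon$, once $T$ is large. Equivalently, for all $\epsilon$ and $D$, the fraction of singular values of $X$ above $T^\epsilon\Phi$ is at most $T^{-D}$. For functions of $\nu$ this is Definition \ref{dom}. By the triangle and H\"older inequalities, such bounds may be added and multiplied. Moreover,
\begin{equation}\label{rules}
Y\prec\Phi,\quad\row(X),\col(X)\prec\Phi'\qquad\Longrightarrow\qquad\row(XY),\col(YX)\prec\Phi^2\Phi',
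\end{equation}
where each conclusion needs only the corresponding hypothesis on $X$. To see this, split $Y=Y_1+Y_2$ with $\|Y_1\|\le T^\epsilon\Phi$ and $\|Y_2\|_{2p}\le T^{-D}$. Then use $\row(XY)\le2\|Y_1\|^2\row(X)+2\row(XY_2)$, and argue in the same way for $\col$. Finally, $\row(yX)=y\,\row(X)y^*$ and $\col(Xy)=y^*\col(X)y$ for $y\in\mathcal A$.

\subsection{Two inequalities}
Let $\psi$ be a unit vector and $\varrho$ an invertible density matrix on a finite-dimensional Hilbert space. Monotonicity of quantum relative entropy \cite{Li} gives, in any orthonormal basis,
\begin{equation}\label{lind}
\sum_\zeta|\psi_\zeta|^2\log\frac{|\psi_\zeta|^2}{\varrho_{\zeta\zeta}}\le-\langle\psi,(\log\varrho)\psi\rangle .
\end{equation}
Let $\U$ be a determinantal measure with Hermitian kernel on a finite set $\Lambda$. Let $F$ be a function that changes by at most $1$ when one site is changed. By \cite{PP} there is a numerical constant $c>0$ such that
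\begin{equation}\label{conc}
\U\Big(\Big|F-\int F\,\dd\U\Big|>t\Big)\le5\exp\big(-ct^2/|\Lambda|\big),\qquad t>0.
\end{equation}

\end{document}
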